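\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{Amenable separation in $4$--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a properly immersed capped grope of class $k\geq 3$ can be separated from $k-1$ surfaces by a disk which is also $\pi_1$--null in any given amenable group. The bound $k-1$ is sharp. It follows that all amenable groups are good, so the disk embedding theorem, surgery and the $s$--cobordism theorem hold for topological $4$--manifolds with amenable fundamental group. The proof combines grope splitting with an average over a F\o lner set, which replaces the pigeonhole count of caps.
\end{abstract}

\maketitle

Topological surgery in dimension four and the five--dimensional $s$--cobordism theorem rest on Freedman's disk embedding theorem, which is available when the fundamental group $\pi$ is \emph{good} \cite{FQ,BKKPR}. Goodness is a question about capped gropes: does the neighborhood of a capped grope contain a disk whose double point loops all die in $\pi$? A companion question asks for a disk avoiding a family of surfaces that cross the caps. Both have answers based on counting. A capped grope of height $h$ can be separated from $2^h-1$ surfaces \cite[Theorem 1]{K1}. It contains a $\pi_1$--null disk if its double points represent at most $2^h-1$ elements of $\pi$; see \cite[Theorem 3.5]{FT} and \cite[Theorem 3]{K1}.

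In this paper we replace the count of group elements by an isoperimetric condition, and we solve the two problems with a single disk. The condition always holds in an amenable group, however many elements the double points represent. In particular, all amenable groups are good.

Freedman \cite{F} proved that elementary amenable groups are good. Freedman--Teichner \cite{FT} and Krushkal--Quinn \cite{KQ} extended this to the class $\mathcal{SG}$ built from groups of subexponential growth by extensions and direct limits. Krushkal \cite{K2} recently proved that groups of finite \emph{collision rank} are good. This gave the first examples outside $\mathcal{SG}$, inside topological full groups of certain subshifts. These examples are amenable and not finitely presented. In the other direction, a recent preprint of OpenAI \cite{O} states that no group containing a nonabelian free group is good. That result is not used in our proofs.

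Our terminology is that of \cite{FQ,KQ}. Manifolds and maps are smooth, and intersections are transverse. A capped grope $(g^c,\gamma)$ is disk-like, has attaching circle $\gamma$, and comes with its untwisted thickening. It is \emph{properly immersed} if its only double points are intersections between caps. Its first stage is the \emph{base}, and a dual pair of subgropes attached to the base is a \emph{branch}. A branch is \emph{dyadic} if all its surfaces above the base have genus one. A cap has \emph{class} $1$, and a capped grope has class (at least) $k$ if the classes of the two subgropes in each branch add up to at least $k$. Thus height $h$ gives class $2^h$, and height $1.5$ gives class $3$.

Let $N$ be a regular neighborhood of $g^c$, and let $\phi\colon\pi_1N\to\pi$ be a homomorphism. A double point with ordered sheets determines a loop, which leaves the base point along the first sheet and returns along the second. The abstract capped grope is simply connected, so the image of this loop in $\pi$ is well defined. We call it the \emph{element} of the double point. Reversing the order of the sheets inverts it. An immersed disk is \emph{$\pi_1$--null under $\phi$} if all its double points have trivial element.

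\begin{thm}[Amenable separation]\label{main}
Let $(g^c,\gamma)$ be a capped grope of class $k\geq3$, properly immersed in a $4$--manifold $M$, with regular neighborhood $N$. Let $\phi\colon\pi_1N\to\pi$ be a homomorphism to an amenable group. Let $\Sigma_1,\dots,\Sigma_m$, where $m\leq k-1$, be pairwise disjoint properly immersed surfaces in $M$ which miss the body of $g^c$. Then there are
\begin{itemize}
\item a regular homotopy from $\{\Sigma_i\}$ to surfaces $\{\Sigma_i'\}$, supported in $N$, during which the surfaces remain pairwise disjoint, and
\item an immersed disk $\Delta\subset N$ with the same framed boundary as $g^c$,
\end{itemize}
such that $\Delta$ is disjoint from all the $\Sigma_i'$ and is $\pi_1$--null under $\phi$. The bound $k-1$ is sharp.
\end{thm}

For $k=2^h$ and trivial $\pi$ this is the exponential separation theorem of \cite{K1}, for properly immersed gropes. So $\pi_1$--nullity costs neither extra height nor a smaller number of surfaces.

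Here is the idea, in the absence of the surfaces. After splitting, every branch has $k$ caps, and it is enough to choose one cap in each branch so that the chosen caps are embedded and disjoint. A chain of intersecting caps whose elements multiply to $1$ can be used to remove a branch. When no short chain of this kind is left, the pattern of intersections looks locally like a $k$--regular tree mapped injectively to $\pi$. Each translate of a F\o lner set cuts finite subtrees out of this tree. We weigh a cap by the average fraction of such a subtree that lies beyond it. The weights in one branch add up to less than $1$, while the weights of two intersecting caps add up to almost $1$. Hence the lightest caps do not meet.

\begin{thm}\label{good}
Every amenable group is good.
\end{thm}

By definition, $\pi$ is good if, for each properly immersed capped grope of height $1.5$ and each homomorphism $\phi$ from its fundamental group to $\pi$, its thickening contains an immersed disk with the same framed boundary which is $\pi_1$--null under $\phi$ \cite[Definition 12.12]{BKKPR}. This is the case $k=3$, $m=0$ of Theorem \ref{main}. \qed

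\medskip
Consequently the disk embedding theorem \cite{FQ,PRT}, and with it the surgery and $s$--cobordism theorems \cite{FQ}, hold for topological $4$--manifolds with amenable fundamental group. Theorem \ref{good} applies to the Basilica group and to the topological full groups of all minimal Cantor systems, which are amenable by \cite{BV} and \cite{JM}. It also applies to the finitely presented amenable group outside $\mathcal{SG}$ constructed in \cite{BV}. So there are finitely presented good groups outside $\mathcal{SG}$, as asked for in \cite{K2}.

The proof of Theorem \ref{main} uses only one finite subset of $\pi$, and gives the following statement for arbitrary groups.

\begin{thm}[Isoperimetric contraction]\label{iso}
The disk and the homotopy of Theorem \ref{main} exist for any group $\pi$ and any $k\geq2$, provided there are finite sets $E,F\subset\pi$, with $F\neq\emptyset$ and $m+|E|\leq k-1$, such that each double point element $s\neq1$ of $g^c$ satisfies
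\[
s\in E\cup E^{-1}\qquad\text{or}\qquad |F\cap Fs|\geq\frac{2}{k-|E|}\,|F|.
\]
\end{thm}

For properly immersed gropes, the exponential bound of \cite{FT,K1} on the number of elements is the case where $m=0$ and only the first alternative is used. With $E=\emptyset$, a grope of height $h$ may have any number of elements, as long as each satisfies $|F\cap Fs|\geq2^{1-h}|F|$.

One would like to know that a group is good \emph{if and only if} it is amenable. We do not prove the ``only if'' part. Granting \cite{O}, the groups left undecided are the nonamenable ones with no nonabelian free subgroup. We do show, in Proposition \ref{limit}, that the combinatorial step of our proof fails for every nonamenable group.

A few words on the relation to earlier proofs are in order. All the geometric moves come from \cite{FQ,K1,KQ}. Lemmas \ref{uniform} and \ref{remove} adapt the uniform types and the branch elimination of \cite{KQ}; we prove them because we need to carry the surfaces $\Sigma_i$ along. In \cite{KQ} the growth hypothesis guarantees that elimination continues until no branch is left, and \cite{K2} iterates that argument. Here elimination may get stuck, and the new step, Lemma \ref{weights}, produces the disk from what remains. The use of almost invariant measures to orient the edges of a tree is known in Borel combinatorics; see Naryshkin--Vaccaro \cite{NV}, and Elek--Tim\'ar \cite{ET} for a closely related selection of edges. The game in the proof of Proposition \ref{limit} follows the method of Marks \cite{Ma}.

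\medskip
\noindent\textbf{Proof of Theorem \ref{main}.}
We use four standard moves. Each is performed in a sufficiently thin neighborhood of the current branch, so that it creates only the intersections listed.

\begin{itemize}
\item[(S)] \emph{Splitting} (\cite[Lemma 4]{K1}, \cite[\S2.3]{KQ}). A capped grope can be split into one with dyadic branches, without lowering its class. Further, suppose the intersection points on one cap of a dyadic branch are divided into two sets. The branch can be replaced by two of the same shape: that cap is cut in two according to the division, and each other cap is replaced by two parallel copies. Every new intersection point is parallel to an old one, and parallel double points have the same element.

\item[(C)] \emph{Contraction} (\cite[\S\S1.2, 2.1]{KQ}). A dyadic branch can be contracted across any one of its caps $C$. The branch disappears, its other caps are discarded, and the base acquires parallel copies of $C$, with their intersections. In the same way a top stage torus with its two caps can be contracted to a single cap.

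\item[(P)] \emph{Pushing down and back up} (\cite[\S2.2]{KQ}). Let $C_1\neq C_2$ be caps of a dyadic branch. Then $C_1$ has a framed transverse sphere, made of parallel copies of $C_2$ and pieces near the body, which bounds a $3$--ball in the model. Tubing a surface $W$ into this sphere is a regular homotopy, supported near the body, $C_2$, and an arc in $C_1$. It removes a chosen point of $W\cap C_1$, and makes $W$ meet whatever $C_2$ meets. Suppose $W$ is the base, the removed point has element $t$, and $C_2$ meets a cap $X$ with element $s$. Then the corresponding new points of $W\cap X$ have element $ts$. Here sheets are ordered as written.

\item[(D)] \emph{Pushing down} (\cite[\S2.5]{FQ}). Finger moves replace an intersection of the base with a cap by self-intersections of the base with the same element.
\end{itemize}

Moves (S) and (C) take place in the model, and (P) and (D) are regular homotopies fixed near the boundary. So the framed boundary never changes.

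Using (S), and then (C) on top stages, we arrange that every branch is dyadic and has exactly $k$ caps. Number the caps of each branch from $1$ to $k$, and order the two sheets at each double point. These choices are inherited under further splitting. Call a configuration of grope and surfaces \emph{admissible} if its only intersections are between two caps, between a cap and a surface $\Sigma_i$, of a surface $\Sigma_i$ with itself, or of the base with itself with trivial element. The initial configuration is admissible.

An admissible configuration determines a finite graph $\Gamma$. Its vertices are the branches. A vertex $v$ has $k$ \emph{ports} $(v,p)$, one for each of its caps $C(v,p)$. Each intersection of two caps is an \emph{edge} joining their ports. Each intersection of a cap with $\Sigma_i$ is a \emph{leg} of \emph{color} $i$ at that port. A \emph{step} is an oriented edge or a leg. An oriented edge $e$ from $(v,q)$ to $(w,p)$ has the \emph{label}
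\[
\lambda(e)=(q,p,\varepsilon,s).
\]
Here the sign $\varepsilon$ is $+$ if the initial sheet is the first one in the chosen order, and $s$ is the element computed from the initial sheet to the terminal sheet. The reversed edge $\bar e$ has label $(p,q,-\varepsilon,s^{-1})$. A leg of color $i$ at $(v,q)$ has label $(q,i)$.

A \emph{path} is a sequence of steps, of which only the last may be a leg. Each step starts at the vertex where the previous one ended, \emph{through a different port}. The \emph{word} of a path is its sequence of labels, and its \emph{itinerary} is the sequence of the numbers of its initial ports. We call $\Gamma$ \emph{$n$--reduced} if the following hold.

\begin{itemize}
\item[(R0)] Two paths of length at most $n$ with the same initial vertex and the same itinerary have the same word.
\item[(R1)] Every port carries a step.
\item[(R2)] No path consisting of $l$ edges, $1\leq l\leq n$, has elements with product $s_1\cdots s_l=1$.
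\item[(R3)] If a port of $v$ carries a leg of color $i$, then no path of length at most $n$ leaving $v$ through another port ends with a leg of color $i$.
\end{itemize}

By (R0), all steps at one port have the same label. In particular a port carries only legs or only edges.

A \emph{selection} is a choice of one port at each vertex, such that no chosen port carries a leg and no edge has both ends at chosen ports. Given a selection, contract every branch across its chosen cap. The chosen caps are embedded, pairwise disjoint, and disjoint from the base and the surfaces. The result is therefore a disk which misses the surfaces and whose only double points are those of the base. This is the required disk $\Delta$.

Since $\pi$ is amenable and $2/k<1$, F\o lner's criterion gives a finite nonempty set $F\subset\pi$ with
\begin{equation}\label{folner}
|F\cap Fs|\geq\frac2k\,|F|
\end{equation}
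for each of the finitely many double point elements $s$ of $g^c$. Put $n=2|F|$. No move will introduce a new element among the edges of $\Gamma$, so $F$ and $n$ stay fixed.

We begin with the special case in which $\Gamma$ is $n$--reduced. The next lemma concerns labeled graphs only, and holds for any group.

\begin{lemma}[Weights]\label{weights}
Let $F\subset\pi$ be finite and nonempty, let $\Gamma$ be $2|F|$--reduced with legs of at most $m$ colors, and let $r>m$. There are numbers $a(v,p)\geq0$ with the following properties.
\begin{enumerate}
\item If exactly $j$ ports of $v$ carry legs, then $j\leq m$, and the sum of $a(v,p)$ over the other ports of $v$ is less than $(r-j)|F|/r$.
\item If an edge with element $s$ joins $(v,p)$ to $(w,q)$, then $a(v,p)+a(w,q)\geq|F\cap Fs|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $n=2|F|$. We will use the following extension property. Let $u$ be the word of a path from $v$ of length at most $n$. Then \emph{every} path from $v$ whose word is an initial segment of $u$ extends to a path with word $u$. Indeed, follow the itinerary of $u$. At each stage (R1) supplies a step, and (R0) shows that it has the prescribed label.

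For a vertex $v$ and $x\in F$, let $K(v,x)$ be the set of words of those paths from $v$ whose edge elements $s_1,s_2,\dots$ satisfy
\[
xs_1\cdots s_i\in F\quad\text{for all }i.
\]
The empty word is included, and a final leg imposes no condition. Such a path has at most $|F|-1$ edges. Otherwise two of the $|F|+1$ points $x,xs_1,\dots,xs_1\cdots s_{|F|}$ would coincide, contradicting (R2). So $K(v,x)$ is finite, and its words have length at most $|F|$.

Call a word \emph{colored} if it ends with a leg. We claim that distinct colored words in $K(v,x)$ have distinct colors. By (R0), neither of their itineraries is an initial segment of the other. By the extension property, the two words are realized by paths which coincide up to some vertex and leave it through different ports. Start at the vertex carrying the first leg, follow the first path backwards to this vertex, and then follow the second path to its leg. This is a path of length less than $2|F|$, and it does not start at the port of the first leg. By (R3) the two colors differ. Hence $K(v,x)$ has at most $m<r$ colored words.

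Define a probability measure on $K(v,x)$ by giving mass $1/r$ to each colored word and spreading the remaining, positive, mass evenly over the uncolored words. Let $\mu_{v,x}(p)$ be the mass of the nonempty words which start at port $p$, and set
\[
a(v,p)=\sum_{x\in F}\mu_{v,x}(p).
\]

Each port of $v$ with a leg contributes a colored word of length one to $K(v,x)$, so $j\leq m$. These words have total mass $j/r$, and the empty word has positive mass. Thus the sum of $\mu_{v,x}(p)$ over the other ports is less than $1-j/r$. Summing over $x$ proves (1).

For (2), let $e$ run from $(v,p)$ to $(w,q)$ with element $s$, and suppose that $x$ and $xs$ both lie in $F$. By (R0) and the extension property, each word of $K(v,x)$ starting at port $p$ is realized by a path beginning with $e$. So these words are exactly the words $\lambda(e)u$, where $u\in K(w,xs)$ is empty or starts at a port other than $q$. The same holds with the two ends of $e$ exchanged. We obtain a bijection $K(v,x)\to K(w,xs)$, which sends $\lambda(e)u$ to $u$ and sends every other word $u$ to $\lambda(\bar e)u$. It preserves being colored, and hence preserves mass. It carries the words starting at $p$ onto the words not starting at $q$. Therefore
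\[
\mu_{v,x}(p)+\mu_{w,xs}(q)=1.
\]
There are $|F\cap Fs|$ points $x\in F$ with $xs\in F$. Summing over them proves (2).
\end{proof}

Apply the lemma with $r=k$. A vertex with $j$ ports carrying legs has $k-j\geq1$ other ports. By (1), one of these has $a(v,p)<|F|/k$; choose it. If an edge with element $s$ joined two chosen ports, then (2) would give $|F\cap Fs|<2|F|/k$, contrary to \eqref{folner}. So we have a selection, and the special case is proved.

Two more lemmas bring the general case into this form. Neither uses any assumption on $\pi$ or on $m$.

\begin{lemma}[Uniform splitting]\label{uniform}
For any $n$, the grope can be split so that its graph satisfies {\rm(R0)}.
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=0$ being empty. Suppose $\Gamma$ satisfies (R0) for $n$. Let $\tau(w)$ be the set of words of paths of length at most $n$ from $w$. For an oriented edge $e$ ending at $w$ put $f(e)=(\lambda(e),\tau(w))$, and for a leg let $f$ be its label.

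The graph of any splitting maps to $\Gamma$, preserving ports and labels, and we pull $f$ back by this map. Treat the ports $(v,p)$ of $\Gamma$ one after another. Using (S), split each branch lying over $v$ until $f$ is constant on its $p$-th cap. Later splittings add only steps parallel to existing ones, so they do not spoil this. After finitely many splittings, $f$ is constant on every port of the new graph.

Take two paths in the new graph, of length at most $n+1$, with the same initial vertex and itinerary. Their first steps have the same value of $f$, and so the same label. If the paths continue, their remaining parts project to paths in $\Gamma$ from vertices $w,w'$ with $\tau(w)=\tau(w')$. The words of both parts then lie in $\tau(w)$ and have the same itinerary. They agree by (R0) for $\Gamma$.
\end{proof}

Write $\Gamma-v$ for the graph obtained by deleting a vertex $v$ with all its edges and legs.

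\begin{lemma}[Removing a branch]\label{remove}
Suppose the graph $\Gamma$ of an admissible configuration satisfies {\rm(R0)} but is not $n$--reduced. Then the moves produce an admissible configuration with graph $\Gamma-v$, for some vertex $v$. The surfaces $\Sigma_i$ remain pairwise disjoint throughout.
\end{lemma}

\begin{proof}
If (R1) fails, some cap has no intersections. Contract its branch across it.

Suppose (R2) fails. Take a path from $v$ with labels $(q_j,p_j,\varepsilon_j,s_j)$, $1\leq j\leq l\leq n$, and with $s_1\cdots s_l=1$. Let $V_j$ be the set of endpoints of paths in $\Gamma$ from $v$ with itinerary $q_1,\dots,q_j$, and let $V_0=\{v\}$. By (R0), for $0\leq j<l$ and $u\in V_j$, every step at $(u,q_{j+1})$ is an edge with label $(q_{j+1},p_{j+1},\varepsilon_{j+1},s_{j+1})$. It ends in $V_{j+1}$. This has the following consequence:
\begin{equation}\label{disjoint}
\text{the caps }C(u,q_{j+1}),\ u\in V_j,\text{ are embedded, pairwise disjoint, and miss all }\Sigma_i.
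\end{equation}
Indeed, a double point among them would give two such steps with opposite signs.

Contract $v$ across $C(v,q_1)$. From now on only the base is moved. We arrange the following for $j=1,\dots,l$ in turn:

\begin{quote}
The base misses all $\Sigma_i$, and its double points have trivial element. Each of its intersections with a cap lies on some $C(u,p_j)$ with $u\in V_j\smallsetminus\{v\}$, and has element $s_1\cdots s_j$.
\end{quote}

For $j=1$ this follows from \eqref{disjoint}. Suppose it holds for some $j<l$. Apply (P) to each of the intersection points just described, with $C_1=C(u,p_j)$ and $C_2=C(u,q_{j+1})$. Since $q_{j+1}\neq p_j$, the caps $C_2$ miss the base at the start of this round. By \eqref{disjoint} they miss it throughout the round, because the new parts of the base are parallel to these same caps or lie near the body. So the base gains no double points and no intersections with the $\Sigma_i$. Its new intersections lie on caps $C(u',p_{j+1})$ with $u'\in V_{j+1}\smallsetminus\{v\}$, and have element $s_1\cdots s_{j+1}$. This completes the induction.

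When $j=l$, all intersections of the base with caps have trivial element, and we remove them by (D). The configuration is admissible again. No remaining cap and no surface $\Sigma_i$ has moved, so its graph is $\Gamma-v$.

Finally suppose (R3) fails. Then $(v,p_0)$ carries legs of color $i$, and a path from $v$ with itinerary $q_1,\dots,q_l$, where $q_1\neq p_0$, ends with a leg of color $i$. By (R0), the cap $C(v,p_0)$ meets only $\Sigma_i$. Define $V_0,\dots,V_{l-1}$ as before, and keep the branch $v$ for now. Perform $l$ rounds of (P) on $\Sigma_i$. The first round pushes all points of $\Sigma_i\cap C(v,p_0)$ across $C(v,q_1)$. For $1\leq j<l$, round $j+1$ pushes the intersections with caps created in round $j$ across the caps $C(u,q_{j+1})$, $u\in V_j$.

By (R0), the caps used as $C_2$ in the first $l-1$ rounds carry only edges of $\Gamma$, and those used in the last round carry only legs of color $i$. So the homotopy stays away from the other surfaces, and the last round creates only self-intersections of $\Sigma_i$. Now $C(v,p_0)$ has no intersections, and the graph is otherwise unchanged. Contract $v$ across this cap.
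\end{proof}

We can now finish the general case. Apply Lemma \ref{uniform} with $n=2|F|$. Property (R0) passes from $\Gamma$ to $\Gamma-v$, so Lemma \ref{remove} can be applied repeatedly. Each application removes a vertex, and we end with an $n$--reduced graph, possibly empty. Its edge elements still satisfy \eqref{folner}. The special case gives a selection, and hence the disk $\Delta$.

Sharpness is shown by the example in \cite{K1}. Take an embedded capped grope with one dyadic branch and $k$ caps. Let $M=N=B^4$ be its thickening, and let $\Sigma_1,\dots,\Sigma_k$ be normal disks to the caps. The curves $\gamma,\partial\Sigma_1,\dots,\partial\Sigma_k$ form an iterated Bing double of the Hopf link. This link has a nonzero Milnor invariant with distinct indices \cite{Mi}, so its components do not bound disjoint maps of disks in $B^4$. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{iso}.}
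Only the selection changes. At the start, order the sheets at each double point with element in $E\cup E^{-1}$ so that the element from the first sheet to the second lies in $E$. Call the corresponding edges \emph{exceptional}, and the others \emph{ordinary}. Lemmas \ref{uniform} and \ref{remove} give a $2|F|$--reduced graph. Apply Lemma \ref{weights} with $r=k-|E|>m$.

If a vertex $v$ has a port carrying first sheets of exceptional edges, choose such a port, as in \cite{K1}. Otherwise the exceptional edges leaving $v$ have elements in $E^{-1}$. Edges $e,e'$ leaving $v$ through different ports have different elements, by (R2) applied to the path $\bar e\,e'$. So at most $|E|$ ports of $v$ carry exceptional edges. If $j$ ports carry legs, at least $r-j\geq1$ ports carry ordinary edges. By part (1) of the lemma one of these has $a(v,p)<|F|/r$; choose it.

The second sheet of an exceptional edge is never at a chosen port. An ordinary edge has element $s\neq1$ by (R2), so $|F\cap Fs|\geq2|F|/r$ by hypothesis. By part (2) of the lemma, its ends cannot both be chosen. Thus we have a selection. \qed

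\medskip
We end by showing that the selection step characterizes amenability. The statement is about labeled graphs. It does not rule out finding a $\pi_1$--null disk by other means.

\begin{prop}\label{limit}
Fix $k\geq3$. A group $\pi$ is amenable if and only if for every finite $S\subset\pi$ there is an $n$ such that each finite $n$--reduced graph, with $k$ ports at each vertex, no legs, and all elements in $S$, has a selection.
\end{prop}

\begin{proof}
The forward implication was proved above. Suppose $\pi$ is not amenable; we may assume it is finitely generated. We first construct an invariant random forest of large degree (compare \cite{T}).

By Kesten's criterion \cite{Ke}, after passing to a convolution power, there is a finitely supported symmetric probability measure $\nu$ on $\pi$ whose convolution operator on $\ell^2\pi$ has norm at most $1/(8k)$. Thus $\nu^{*j}(s)\leq(8k)^{-j}$ for all $s$ and $j$. Let $S$ be the support of $\nu$ with $1$ removed. Open each edge $\{x,xs\}$, $s\in S$, of the Cayley graph independently, with probability $4k\nu(s)$. The expected number of open edges at $1$ is at least $4k-\frac12$. The expected number of these lying on an open cycle is at most
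\[
\sum_{j\geq3}(4k)^j\nu^{*j}(1)\leq\tfrac14 .
\]
Deleting all edges on open cycles leaves a forest of expected degree greater than $4k-1$.

Now delete, in successive rounds, all edges at vertices of degree less than $k$, and charge each deleted edge to those of its ends that caused the deletion. A vertex is charged at most $k-1$ times in all. Recall the mass transport identity $\mathbb E\sum_y f(1,y)=\mathbb E\sum_y f(y,1)$, valid for nonnegative $f$ with translation invariant law. It shows that the expected degree drops by at most $2(k-1)$. In the limit we get an invariant random forest $\Lambda$, with every degree either $0$ or at least $k$, and with expected degree greater than $2(k-1)$. Direct its edges by independent fair coin tosses.

Fix $n\geq1$. Let $\mathcal T$ be the collection of all $k$--regular subtrees of the Cayley graph, with arbitrary edge directions and port numberings. The directions supply signs, and the edge from $x$ to $xs$ has element $s$, so edges have labels. The \emph{view} of a vertex is the set of words of paths of length at most $n$ starting there. Let $\Gamma$ have one vertex for each view that occurs in $\mathcal T$. Give it one edge for each triple (initial view, label, terminal view) that occurs along a positively directed edge of a tree in $\mathcal T$. This graph is finite and satisfies (R1). By induction on length, the word of a path in $\Gamma$ of length at most $n$ belongs to the view at which the path starts. This gives (R0), and also (R2), since the trees are embedded in the Cayley graph. So $\Gamma$ is $n$--reduced.

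Suppose $\Gamma$ has a selection. Then each vertex of each tree in $\mathcal T$ chooses an incident edge, in a way that depends only on its view, and no edge is chosen at both ends.

For adjacent vertices $x,y$ of $\Lambda$, consider a game in which two players build a subtree of $\Lambda$ around the edge $xy$, one on the side of $x$ and one on the side of $y$. They alternate, each making moves $0,\dots,n$. At move $0$ a player numbers the port at their own end of $xy$. At move $i\geq1$ the player attaches $k-1$ new edges of $\Lambda$ to each of their vertices at distance $i-1$ from that end, and numbers the ports at both ends of the new edges. The final tree extends to a member of $\mathcal T$ and determines the views of $x$ and $y$. Say that $y$ \emph{blocks} $x$ if the player at $y$, moving second, can ensure that $x$ does not choose $xy$.

The game is finite. So if $y$ does not block $x$, the player at $x$, moving first, can ensure that $x$ chooses $xy$, and hence that $y$ does not. The same strategy works when moving second, so $x$ blocks $y$. Thus every edge of $\Lambda$ has a blocked end. Blocking is a local, translation invariant condition. By mass transport, the expected number of neighbors blocking $1$ is at least half the expected degree, which exceeds $k-1$. Hence, in some sample of $\Lambda$, a vertex $x$ is blocked by $k$ distinct neighbors $y_1,\dots,y_k$.

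Give the edge $xy_p$ the port $p$ at $x$, and play the $k$ blocking strategies against one another. In the game on $xy_p$, move $i\geq1$ on the side of $x$ is assembled from the moves $i-1$ of the other $k-1$ strategies. This produces a tree in which $x$ chooses none of its $k$ edges, a contradiction.
\end{proof}

\end{document}
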